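\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\uin}{u^{\rm in}}
\newcommand{\Id}{\mathrm{Id}}
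\DeclareMathOperator{\dvg}{div}

\title[3D Euler equations with rough transport noise]{The critical H\"older exponent of 3D Euler equations perturbed by rough transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euler equations, Kraichnan noise, Onsager's conjecture, convex integration, regularization by noise}

\begin{document}

\begin{abstract}
We study the 3D Euler equations perturbed by a Stratonovich transport noise of spatial regularity $\alpha\le1$, the Kraichnan noise being the main example.
Below the H\"older exponent $\min\{1/3,2\alpha-1\}$, every H\"older continuous datum has infinitely many global, probabilistically strong solutions, and there are solutions whose kinetic energy follows a prescribed profile up to a large stopping time.
For Kraichnan noise this exponent is sharp: above it, solutions are pathwise unique or conserve energy.
In particular, Kraichnan noise restores uniqueness of H\"older solutions if and only if $\alpha\le1/2$.
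Since the noise generates no flow of maps, we do not reduce the problem to a random PDE. We insert the noise one frequency band at a time, allow martingale terms in the error, and remove them by gluing.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Euler equations with transport noise on $\T^3=\R^3/2\pi\Z^3$,
\begin{align}\label{eq:euler}
du+\cP(u\cdot\nabla u)\,dt+\sum_{k\in I}L_ku\circ dB^k=0,\qquad L_ku\coloneqq\cP(\sigma_k\cdot\nabla u).
\end{align}
Here $\cP$ is the orthogonal projection onto \emph{solenoidal} fields, that is, divergence-free fields of zero mean. The set $I$ is finite or countable, the $\sigma_k$ are smooth and divergence-free, and the $B^k$ are independent Brownian motions on a given space $(\Omega,\mathcal F,\{\mathcal F_t\},\PP)$ satisfying the usual conditions.

Hofmanov\'a, Lange and Pappalettera \cite{HLP} showed that a finite sum of smooth modes does not restore uniqueness: they constructed non-unique solutions with H\"older exponent about $10^{-9}$. Their proof composes the solution with the flow of the noise. On the other hand, Coghi and Maurelli \cite{CM} discovered that the spatially \emph{rough} Kraichnan noise does restore uniqueness in a class of 2D flows. Such a noise has no flow of maps \cite{LJR}. This leaves a basic question: how rough must the noise be in order to rule out the wild solutions of the 3D equations?

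We answer this question in the scale of H\"older spaces. For a noise of regularity $\alpha$ put
\[
\vartheta_c(\alpha)\coloneqq\min\{1/3,\;2\alpha-1\}.
\]
We prove that:
\begin{itemize}
\item[\emph{i})] for $0<\vartheta<\vartheta_c$, global $C^\vartheta$ solutions exist for all slightly more regular data and are never unique, and there are solutions with prescribed energy;
\item[\emph{ii})] for the Kraichnan noise, both phenomena cannot persist when $\vartheta>\vartheta_c$, and the fluid at rest stays at rest.
\end{itemize}
Thus Onsager's exponent $1/3$ is unaffected as long as $\alpha\ge2/3$, the value which corresponds to Kolmogorov scaling in Kraichnan's model. It then decreases linearly, and vanishes at $\alpha=1/2$.

\subsection{Rough noise and formulation of the problem}

\begin{definition}\label{def:noise}
The noise has \emph{regularity} $\alpha\in(0,1]$ if there are numbers $c_k>0$ and $n_k\ge1$, with $\{k:n_k\le R\}$ finite for every $R$, such that
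\[
\sum_kc_k^2n_k^{2\gamma}<\infty\quad\forall\gamma<\alpha,\qquad\|\sigma_k\|_{C^j}\le C_jc_kn_k^j\quad\forall j\ge0,
\]
and all but finitely many $\sigma_k$ have zero mean and satisfy $\|\nabla\Delta^{-1}\sigma_k\|_{L^\infty}\le C_0c_k/n_k$.
\end{definition}

No homogeneity or non-degeneracy is required. The noise of \cite{HLP} has regularity $1$.
The \emph{Kraichnan noise} \cite{Kr} of exponent $\alpha\in(0,1)$ and intensity $\nu>0$ consists of the fields
\begin{align}\label{eq:kraichnan}
\sqrt2\,\nu|h|^{-3/2-\alpha}a_{h,j}\cos(h\cdot x),\qquad\sqrt2\,\nu|h|^{-3/2-\alpha}a_{h,j}\sin(h\cdot x),\qquad j=1,2,
\end{align}
where $h$ runs over one representative of each pair $\pm h\in\Z^3\setminus\{0\}$ and $a_{h,1},a_{h,2}$ is an orthonormal basis of $h^\perp$. It has regularity $\alpha$, with $c_k=|h|^{-3/2-\alpha}$ and $n_k=|h|$.

For smooth solenoidal $\varphi$ let $\mathcal A\varphi\coloneqq\frac12\sum_kL_k^2\varphi$. If $\alpha>1/2$ the series converges absolutely in $L^2$, since $\|L_k^2\varphi\|_{L^2}\lesssim c_k^2n_k\|\varphi\|_{C^2}$. For \eqref{eq:kraichnan} it converges for every $\alpha$ when each sine is grouped with its cosine, since each such pair contributes a Fourier multiplier of size at most $Cc_k^2|\xi|^2$.

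\begin{definition}\label{def:sol}
Let $\vartheta\in[0,1)$. A \emph{$C^\vartheta$ solution} of \eqref{eq:euler} is an adapted solenoidal process with trajectories in $C([0,\infty),C^\vartheta(\T^3))$ such that for every smooth solenoidal $\varphi$, almost surely for all $t$,
\begin{align}\label{eq:weak}
\langle u(t)-u(0),\varphi\rangle=\int_0^t\big(\langle u\otimes u,\nabla\varphi\rangle+\langle u,\mathcal A\varphi\rangle\big)ds+\sum_k\int_0^t\langle u,L_k\varphi\rangle\,dB^k .
\end{align}
\end{definition}

The filtration is given and may be the Brownian one, so solutions are probabilistically strong. We only use solenoidal test functions because the pressure has, in general, a martingale part.

\subsection{Main results}

The main result is the following.

\begin{thm}[Global existence and non-uniqueness]\label{thm:cauchy}
Let the noise have regularity $\alpha\in(1/2,1]$, let $0<\vartheta<\vartheta_c(\alpha)$, and let $\uin\in C^{\vartheta'}$ be solenoidal, $\vartheta'>\vartheta$.
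For all $T,E>0$ and $\varkappa\in(0,1)$ there is a $C^\vartheta$ solution with $u(0)=\uin$ and $\PP\{\|u(T)\|_{L^2}\ge E\}\ge\varkappa$.
In particular, the $C^\vartheta$ solutions starting from $\uin$ have infinitely many different laws.
\end{thm}

For suitable data, non-uniqueness persists among solutions that dissipate energy up to a large stopping time.

\begin{thm}[Prescribed energy]\label{thm:energy}
Let the noise and $\vartheta$ be as above, and let $T>0$, $\varkappa\in(0,1)$, $M\ge1$, $e_0\in[1/M,M]$. There is a deterministic $\uin\in C^\vartheta$ with the following property.
For every $e\in C^1([0,T])$ with
\begin{align}\label{eq:profile}
e(0)=e_0,\qquad1/M\le e\le M,\qquad|e'|\le M,
\end{align}
there are a $C^\vartheta$ solution with $u(0)=\uin$ and a stopping time $\ft\le T$ such that $\PP\{\ft=T\}\ge\varkappa$ and, almost surely, $\|u(t)\|_{L^2}^2=e(t)$ for all $t\in[0,\ft]$.
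\end{thm}

The range of exponents is optimal, by the next result.

\begin{thm}[Rigidity]\label{thm:rigid}
Consider the Kraichnan noise of exponent $\alpha\in(0,1)$, and let $\vartheta\in[0,1)$.
\begin{itemize}
\item[$i$)] If $\vartheta>2\alpha-1$, two $C^\vartheta$ solutions with the same initial datum coincide almost surely.
\item[$ii$)] If $\vartheta>\max\{1/3,1-\alpha\}$, every $C^\vartheta$ solution has almost surely constant energy.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:sharp}
Consider the Kraichnan noise of exponent $\alpha\in(0,1)$, and let $\vartheta\in(0,1)$.
There is a non-zero $C^\vartheta$ solution starting from $0$ if $\vartheta<\vartheta_c(\alpha)$, and there is none if $\vartheta>\vartheta_c(\alpha)$.
Pathwise uniqueness holds in the class of all H\"older continuous solutions if and only if $\alpha\le1/2$.
\end{cor}

Indeed, if $\vartheta>\vartheta_c$ and part $i$) does not apply, then $1/3<\vartheta\le2\alpha-1$. Hence $\alpha>2/3$ and part $ii$) applies.

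The exponent $2\alpha-1$ has a simple meaning. At frequency $\lambda$, a $C^\vartheta$ flow evolves on the time scale $\tau=\lambda^{\vartheta-1}$. During this time the modes of the noise with frequency below $\lambda$ deform the fluid by $\tau^{1/2}\lambda^{1-\alpha}$, which is small exactly when $\vartheta<2\alpha-1$.

We do not treat the endpoint $\vartheta=\vartheta_c>0$, and Theorem \ref{thm:rigid} makes no claim of existence. As in \cite{HLP}, the energy in Theorem \ref{thm:energy} is not controlled after $\ft$.

\subsection{Bibliographic discussion}
Without noise, energy conservation above the exponent $1/3$ is proved in \cite{CET}. The flexible side was initiated by De Lellis and Sz\'ekelyhidi \cite{DLS13,DLS14} and settled by Isett \cite{Is}; energy profiles were prescribed in \cite{BDSV} and initial data in \cite{KMY}. For additive noise the exponent $1/3$ was reached by L\"u, L\"u and Zhu \cite{LLZ}. Convex integration with transport noise was developed in \cite{HLP,Pa,LRS}, always for smooth coefficients and by means of their flow. For other recent results on 3D fluids with transport noise, see \cite{Go} on local smooth solutions, \cite{GL} on measure-valued solutions, and \cite{Ag} on the prevention of blow-up for the Navier--Stokes equations.

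Uniqueness by Kraichnan noise rests on \emph{anomalous regularization}: in negative Sobolev norms the noise acts on average like $-(-\Delta)^{1-\alpha}$. See \cite{CM,BG} for 2D fluids, \cite{GGM} for passive scalars, \cite{BGM} for passive vectors, and \cite{LT} for the torus. Our proof of Theorem \ref{thm:rigid} $i$) follows this strategy, with a symbol computation that accounts for the projection $\cP$. Theorem \ref{thm:cauchy} shows that the condition it leads to is necessary when $1/2<\alpha\le2/3$. The value $\alpha=1/2$ matches the limit of continuous convex integration for the hypodissipative Navier--Stokes equations \cite{CDD}.

\subsection{Main novelties}
We borrow the Mikado flows of \cite{DS}, the gluing technique of \cite{Is} and the space-time cutoffs of \cite{BDSV}. The treatment of the datum comes from \cite{KMY}, and the continuation after a stopping time is as in \cite{LLZ}. The following points are specific to our problem.
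\begin{enumerate}
\item The approximate solution at step $q$ sees only the modes of the noise up to its own frequency. The noise is never mollified in time.
\item Modes of low frequency are far too large to be errors, since they sweep the fluid across many wavelengths in one time step. We handle them with an Eulerian form of the It\^o--Wentzell formula, in which only $\nabla\sigma_k$ is felt.
\item The error has a martingale part, which no Reynolds stress can absorb. It contains the newly inserted modes and the stretching of the Mikado flows by the noise. We show that gluing converts it into an ordinary stress. For a different use of stochastic integrals in the error, with additive noise, see \cite{CZ}.
\item The induction carries only a Lipschitz bound for the velocity and $W^{-1,p}$ bounds for the errors. We therefore need neither a mollified equation nor a stationary phase lemma.
\end{enumerate}

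\subsection{Frequently used notation}
The torus has measure one, and $\|\cdot\|_r$ is the $L^r(\T^3)$ norm. We write $(\nabla f)_{ij}=\partial_jf_i$ and $(\dvg Z)_i=\partial_jZ_{ij}$, summing over repeated spatial indices. The operator $\Delta^{-1}$ vanishes on constants. For an even integer $p\ge4$, fixed in Section \ref{ssec:param}, put
\[
\cZ\coloneqq\nabla\Delta^{-1},\qquad\|y\|_{-1}\coloneqq\|\cZ y\|_p,\qquad X_k\coloneqq\sigma_k\cdot\nabla,\qquad\mu_k\coloneqq c_kn_k.
\]
If $y$ is solenoidal, then $\cZ y$ is trace-free, $\dvg\cZ y=y$ and $\dvg(\cZ y)^T=0$. Finally, $\psi_\ell$ is an even, compactly supported, smooth mollifier in space at scale $\ell$.

\section{Preliminaries and main iterative proposition}

In the first three subsections we fix $\ell\in(0,1]$, and sums over $k$ run over the finite set $K=\{k:n_k\le1/\ell\}$. Implicit constants do not depend on $\ell$ or $k$.

\subsection{Material differentials}
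A process $f$ on a stochastic interval is \emph{regular} if it is continuous and adapted with values in $C^\infty(\T^3)$, and $df=f_0\,dt+\sum_kf_k\,dB^k$ with progressive coefficients that are almost surely bounded in time in every $C^j$. Given deterministic continuous linear operators $\sA=(\sA_k)$ on $C^\infty$, define
\begin{align}\label{eq:D}
\sD_\sA f\coloneqq\Big(f_0+\sum_k\sA_kf_k+\tfrac12\sum_k\sA_k^2f\Big)dt+\sum_k(f_k+\sA_kf)\,dB^k.
\end{align}
The identity $\sD_\sA f=g\,dt$ is equivalent to $df+\sum_k\sA_kf\circ dB^k=g\,dt$.

\begin{lem}\label{lem:rules}
Let $\sD_\sA f=g\,dt+\sum_kh_k\,dB^k$.
\begin{itemize}
\item[(a)] If $S$ is a continuous linear operator with $S\sA_k=\sA_k'S$, then $\sD_{\sA'}(Sf)=S\sD_\sA f$.
\item[(b)] For any other family $\sM=(\sM_k)$,
\[
\sD_{\sA+\sM}f=\Big(g+\sum_k\sM_kh_k+\tfrac12\sum_k\big([\sA_k,\sM_k]+\sM_k^2\big)f\Big)dt+\sum_k(h_k+\sM_kf)\,dB^k.
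\]
\item[(c)] If $\sA=X$ and $\Psi$ is smooth, then $d\int\Psi(f)\,dx=\int\sD_X\Psi(f)\,dx$ and
\[
\sD_X\Psi(f)=\Big(\Psi'(f)g+\tfrac12\sum_k\Psi''(f)[h_k,h_k]\Big)dt+\sum_k\Psi'(f)h_k\,dB^k.
\]
\end{itemize}
\end{lem}
\begin{proof}
Parts (a) and (b) follow by substitution in \eqref{eq:D}. In (c), the first identity holds since $\dvg\sigma_k=0$. For the second, It\^o's formula and the chain rule for $X_k$ give the second-order terms $\frac12\Psi''[f_k,f_k]+\Psi''[X_kf,f_k]+\frac12\Psi''[X_kf,X_kf]=\frac12\Psi''[h_k,h_k]$.
\end{proof}

\subsection{Commutators}
Let $\sR_{ij}=\partial_i\partial_j\Delta^{-1}$. Polynomials in the $\sR_{ij}$ are bounded on $L^r$, $1<r<\infty$. The entries of $\cP$ and of $\cG\coloneqq\cZ\cP\dvg$ are such polynomials.
An operator $\sM[v]$ depending on a divergence-free field $v$ is \emph{tame} if its entries are fixed finite linear combinations of compositions
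\[
S_1\,\big(\ell^{|\mathbf j|-1}\partial^{\mathbf j}v^i\big)\,S_2,\qquad|\mathbf j|\ge1,
\]
where $S_1,S_2$ are polynomials in the $\sR_{ij}$ and the middle factor is a multiplication operator. It is of \emph{first order} if only $|\mathbf j|=1$ occurs; its norm on $L^r$ is then $\lesssim\|\nabla v\|_\infty$. We also use the scaled jets $J_mf\coloneqq(\ell^{j-1}\nabla^jf)_{1\le j\le m}$.

\begin{lem}\label{lem:comm}
Let $1<r<\infty$. If $\sM$ is tame, $k\in K$ and $\sM_k=\sM[\sigma_k]$, then
\begin{align}\label{eq:tame}
\|\sM_k\|_{L^r\to L^r}\lesssim\mu_k,\qquad\|[X_k,\sM_k]\|_{L^r\to L^r}\lesssim\mu_k^2.
\end{align}
There are tame operators $\sM^1,\dots,\sM^5$, the first three of first order, such that for divergence-free $v$, solenoidal $y$, matrix fields $\zeta$ and arbitrary $f$,
\begin{align}
\cP(v\cdot\nabla y)&=(v\cdot\nabla+\sM^1[v])\,y,\label{eq:I1}\\
\cZ\cP(v\cdot\nabla y)&=(v\cdot\nabla+\sM^2[v])\,\cZ y,\label{eq:I2}\\
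\cP(v\cdot\nabla\cP\dvg\zeta)&=\cP\dvg\,(v\cdot\nabla+\sM^3[v])\,\zeta,\label{eq:I3}\\
J_m(v\cdot\nabla f)&=(v\cdot\nabla+\sM^4[v])\,J_mf,&\|\sM^4[v]\|_{L^r\to L^r}&\lesssim\|J_mv\|_\infty,\label{eq:I4}\\
J_m\cP(v\cdot\nabla y)&=(v\cdot\nabla+\sM^5[v])\,J_my,&\|\sM^5[y]J_my\|_r&\lesssim\|\nabla y\|_\infty\|J_my\|_r.\label{eq:I5}
\end{align}
Finally, if $y=\dvg\Xi$ with $\Xi$ skew-symmetric, for instance $\Xi=\cZ y-(\cZ y)^T$, then
\begin{align}\label{eq:skew}
\|\cZ\cP(y\cdot\nabla f)\|_r\lesssim\|\Xi\|_r\|\nabla f\|_\infty .
\end{align}
\end{lem}
\begin{proof}
Since $\dvg v=0$, we have the operator identities $[v\cdot\nabla,\partial_a]=-(\partial_av^i)\partial_i=-\partial_i(\partial_av^i)$ and $[v\cdot\nabla,\Delta^{-1}]=-\Delta^{-1}[v\cdot\nabla,\Delta]\Delta^{-1}$. They give
\[
[v\cdot\nabla,\sR_{ac}]=-(\partial_av^i)\sR_{ic}+\sR_{ai}(\partial_jv^i)\sR_{jc}+\sR_{aj}(\partial_jv^i)\sR_{ic}-\sR_{ai}(\partial_cv^i).
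\]
Hence the commutator of $v\cdot\nabla$ with any polynomial in the $\sR_{ij}$ is tame of first order. The commutator of $X_k$ with multiplication by $\ell^{|\mathbf j|-1}\partial^{\mathbf j}\sigma_k^i$ is multiplication by a function bounded by $C(\ell n_k)^{|\mathbf j|-1}c_k^2n_k^2\lesssim\mu_k^2$. This proves \eqref{eq:tame}.

Take $\sM^1[v]=-[v\cdot\nabla,\cP]$. From $v\cdot\nabla\dvg Z=\dvg(v\cdot\nabla Z-Z\nabla v^T)$, $\cG\cZ y=\cZ y$ and $\dvg\cG=\cP\dvg$ we get \eqref{eq:I2} and \eqref{eq:I3} with
\[
\sM^2[v]Z=-[v\cdot\nabla,\cG]Z-\cG(Z\nabla v^T),\qquad\sM^3[v]\zeta=[v\cdot\nabla,\cG]\zeta-(\cG\zeta)\nabla v^T.
\]
Leibniz' rule gives \eqref{eq:I4}. Applied to $\cP(v\cdot\nabla y)=v\cdot\nabla y-\nabla\Delta^{-1}(\partial_jv^i\partial_iy^j)$, it gives the identity in \eqref{eq:I5}. The bound there is the Gagliardo--Nirenberg inequality $\||\nabla^iF||\nabla^jF|\|_r\lesssim\|F\|_\infty\|\nabla^{i+j}F\|_r$ for $F=\nabla y$. Lastly, $(\dvg\Xi)\cdot\nabla f=\dvg(\nabla f\,\Xi)$ for skew-symmetric $\Xi$, which gives \eqref{eq:skew}.
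\end{proof}

\subsection{Transport estimate}

\begin{lem}\label{lem:transport}
Let $\tau,\Lambda>0$ be constants with $\tau\sum_k\mu_k^2\lesssim1$, and let $\sM_k=\sM[\sigma_k]$ with $\sM$ tame. Let $f$ be regular on $[s,\fs]$, where $\fs\le s+2\tau$ is a stopping time, and suppose that
\[
\sD_{X+\sM}f+v\cdot\nabla f\,dt=g\,dt+\sum_kh_k\,dB^k,\qquad\dvg v=0,
\]
where almost surely
\[
\|f(s)\|_p\lesssim\Lambda,\qquad\tau\|g\|_p\lesssim\|f\|_p+\Lambda,\qquad\tau\sum_k\|h_k\|_p^2\lesssim\Lambda^2.
\]
Then there are $c,N_*>0$, depending only on $p$, $\sM$ and the implicit constants, such that
\[
\PP\Big\{\sup_{[s,\fs]}\|f\|_p\ge N\Lambda\Big\}\le e^{-c(\log N)^2}\qquad\forall N\ge N_*.
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:rules}(b) and \eqref{eq:tame}, $\sD_Xf+v\cdot\nabla f\,dt=\tilde g\,dt+\sum_k\tilde h_k\,dB^k$ with
\[
\tau\|\tilde g\|_p\lesssim\|f\|_p+\Lambda,\qquad\tau\sum_k\|\tilde h_k\|_p^2\lesssim(\|f\|_p+\Lambda)^2.
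\]
Apply Lemma \ref{lem:rules}(c) to $\Psi=|\cdot|^p$. The term containing $v$ integrates to zero. By H\"older's inequality, $\Theta=\Lambda^p+\|f\|_p^p$ has drift bounded by $C\Theta/\tau$ and quadratic variation rate bounded by $C\Theta^2/\tau$. Hence $\log\Theta(t)\le\log(C\Lambda^p)+\mathcal M_t$, where $\mathcal M$ is a continuous martingale starting from $0$ with $\langle\mathcal M\rangle\le C$. The exponential martingale inequality concludes the proof.
\end{proof}

\subsection{Choice of parameters}\label{ssec:param}
Until the end of Section \ref{sec:proof} the noise has regularity $\alpha>1/2$. Fix $T>0$, $M\ge1$ and exponents
\[
\gamma<\alpha,\qquad0<\beta<\min\{1/3,2\gamma-1\},\qquad\beta<\beta'<1.
\]
We treat two cases at once. They differ in the data and in the value of an amplitude $A\in[1,a^3]$.
\begin{itemize}
\item[(C)] We are given a solenoidal $\mathcal F_0$-measurable $\uin$ with $\|\uin\|_{C^{\beta'}}\le M$, and $A=a^3$.
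\item[(E)] We are given a profile $e$ satisfying \eqref{eq:profile}, and $A=a^{b\beta}$.
\end{itemize}
For $q\ge0$ define
\begin{gather*}
\lambda_q=a^{b^q},\qquad\delta_q=A^2\lambda_q^{-2\beta},\qquad N_q=\lambda_q^\varepsilon,\qquad\tau_q^{-1}=N_q^6\delta_q^{1/2}\lambda_q,\\
\ell_q=N_q^{-3}\tau_q\delta_{q+1}^{1/2}=\lambda_q^{-\varsigma},\qquad\varsigma=1+\beta(b-1)+9\varepsilon,\qquad K_q=\{k:n_k\le1/\ell_q\}.
\end{gather*}
In case (E) we have $\delta_1=1$. We choose $b\in(1,2)$ close to $1$, and then $\varepsilon>0$ small, so that $\varsigma\le3/2$ and
\begin{gather*}
(10+6b)\varepsilon\le(b-1)(1-\beta-2\beta b),\qquad\varsigma\big(2-2\gamma+4(b-1)\big)\le1-\beta,\\
\varsigma(1+\beta')\ge b(2\varsigma-1+\beta),\qquad\varsigma\beta'\ge\beta b+8\varepsilon.
\end{gather*}
The first condition can be met because $\beta<1/3$, the second because $\beta<2\gamma-1$, and the last two because $\beta<\beta'$. Comparing exponents, we obtain respectively
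\begin{gather}
\frac{\delta_{q+1}}{\lambda_{q+1}\ell_q}\le N_q^{-1}\frac{\ell_{q+1}^2}{\tau_{q+1}^2}\le N_q^{-1}\delta_{q+2},\qquad\tau_q\le\delta_{q+1},\label{eq:P1}\\
\tau_q\ell_q^{2\gamma-2}\le N_q^{-6}\Big(\frac{\ell_{q+1}}{\ell_q}\Big)^4\le N_q^{-6}\frac{\tau_{q+1}}{\tau_q},\label{eq:P2}\\
\ell_q^{1+\beta'}\le\frac{\ell_{q+1}^2}{\tau_{q+1}},\qquad\ell_q^{\beta'-1}\le N_q^{-5}\tau_q^{-1}.\label{eq:P3}
\end{gather}
In particular $\lambda_{q+1}\ell_q\ge1$. Note also that $1\le\tau_q^{-1}\le\lambda_q^5$. By Definition \ref{def:noise} and \eqref{eq:P2},
\begin{align}\label{eq:sums}
\tau_q\sum_{k\in K_q}\mu_k^2\lesssim N_q^{-6}\frac{\tau_{q+1}}{\tau_q}\le N_q^{-6},\qquad\sum_{k\notin K_q}c_k^2\lesssim\ell_q^{2\gamma}.
\end{align}
Fix an even integer $p\ge\max\{4,3\varsigma/\varepsilon\}$. Then the scaled Sobolev inequality gives
\begin{align}\label{eq:sobolev}
\|f\|_\infty\lesssim N_q\big(\|f\|_p+\ell_q\|\nabla f\|_p\big).
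\end{align}

The parameter $a$ is chosen last, and large. From now on, implicit constants may depend on the noise, on $T,M,p$ and on the exponents, but not on $a$, $q$, $k$, $t$ or $\omega$. They can thus be absorbed by any positive power of $N_q$. We also take $a$ so large that the exceptional modes of Definition \ref{def:noise} lie in $K_0$.

\subsection{Main proposition}
Write $\sD_q$ for \eqref{eq:D} with the family $(L_k)_{k\in K_q}$. An \emph{approximate solution of level $q$} consists of a stopping time $\ft_q\le T$ and a regular solenoidal process $u_q$ on $[0,\ft_q]$, driven by the modes in $K_q$, such that
\begin{gather}
\sD_qu_q+\cP(u_q\cdot\nabla u_q)\,dt=F_q\,dt+\sum_{k\in K_q}H_{q,k}\,dB^k,\label{eq:approx}\\
\|\nabla u_q\|_\infty\le N_q^{-5}\tau_q^{-1}=N_q\delta_q^{1/2}\lambda_q,\label{eq:lip}\\
\|F_q\|_{-1}\le\ell_q^2\tau_q^{-2},\qquad\sum_{k\in K_q}\|H_{q,k}\|_{-1}^2\le\ell_q^4\tau_q^{-3}.\label{eq:err}
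\end{gather}
In case (C) we also require $u_0(0)=0$ and $u_q(0)=\uin*\psi_{\ell_{q-1}}$ for $q\ge1$. In case (E) we require
\begin{align}\label{eq:en}
\big|e(1-\delta_{q+1})-\|u_q\|_2^2\big|\le\tfrac14\delta_{q+1}e\qquad\text{on }[0,\ft_q].
\end{align}

\begin{prop}\label{prop:it}
If $a$ is large enough, then for every approximate solution of level $q$ there is one of level $q+1$ with $\ft_{q+1}\le\ft_q$, $\PP\{\ft_{q+1}<\ft_q\}\le\lambda_q^{-1}$ and
\begin{align}\label{eq:incr}
\|u_{q+1}-u_q\|_\infty+\lambda_{q+1}^{-1}\|\nabla(u_{q+1}-u_q)\|_\infty\lesssim\delta_{q+1}^{1/2}\qquad\text{on }[0,\ft_{q+1}].
\end{align}
In case (C), $\|u_{q+1}-u_q\|_2\gtrsim\delta_{q+1}^{1/2}$ on $[\tau_q,\ft_{q+1}]$. In case (E), $u_{q+1}(0)$ is a deterministic function of $u_q(0)$ and $e(0)$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:cauchy} and \ref{thm:energy}]
\emph{Step 1.} In both cases $u_0=0$, $\ft_0=T$ is an approximate solution of level $0$. Iterate the proposition and put $\ft=\inf_q\ft_q$. This is a stopping time, and $\PP\{\ft<T\}\le\sum_q\lambda_q^{-1}\to0$ as $a\to\infty$. For $\vartheta_1<\beta$, \eqref{eq:incr} gives $\|u_{q+1}-u_q\|_{C^{\vartheta_1}}\lesssim A\lambda_{q+1}^{\vartheta_1-\beta}$. So $u_q$ converges in $C([0,\ft],C^{\vartheta_1})$, uniformly in $\omega$, to an adapted process $u$ with a deterministic bound.

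\emph{Step 2.} By \eqref{eq:D}, equation \eqref{eq:approx} reads
\[
du_q=\Big(F_q-\cP(u_q\cdot\nabla u_q)+\sum_{k\in K_q}\big(\tfrac12L_k^2u_q-L_kH_{q,k}\big)\Big)dt+\sum_{k\in K_q}(H_{q,k}-L_ku_q)\,dB^k.
\]
Test it with a smooth solenoidal $\varphi$. Since $\ell_q^2\tau_q^{-2}\le\delta_{q+1}$, \eqref{eq:err} gives $|\langle F_q,\varphi\rangle|\lesssim\delta_{q+1}$ and $\sum_k\langle H_{q,k},\varphi\rangle^2\lesssim\delta_{q+1}^2$. Moreover $\|\nabla L_k\varphi\|_2\lesssim\mu_k$, so by \eqref{eq:sums}
\[
\sum_{k\in K_q}|\langle L_kH_{q,k},\varphi\rangle|\lesssim\delta_{q+1}\Big(\tau_q\sum_{k\in K_q}\mu_k^2\Big)^{1/2}\lesssim\delta_{q+1}.
\]
The other terms converge because $u_q\to u$ uniformly and $\sum_kc_k^2n_k<\infty$. Hence \eqref{eq:weak} holds on $[0,\ft]$.

\emph{Step 3.} In case (E), \eqref{eq:en} gives $\|u\|_2^2=e$ on $[0,\ft]$. The datum $u(0)$ is deterministic, and it depends on $e$ only through $e_0$ and $M$. In case (C) we have $u(0)=\uin$, and on $\{\ft=T\}$
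\[
\|u(T)\|_2\ge c\,\delta_1^{1/2}-C\sum_{q\ge2}\delta_q^{1/2}\ge\tfrac c2\,a^{3-\beta b}
\]
for large $a$. The right-hand side exceeds $E$ if $a$ is large enough.

\emph{Step 4.} Choose $\vartheta_c>\vartheta_1>\vartheta_2>\dots>\vartheta$, with $\vartheta_1<\vartheta'$ in Theorem \ref{thm:cauchy}. The previous steps, with suitable $\beta,\beta',\gamma$, give a solution with the required properties on $[0,\ft^1]$, where $\ft^1=\ft$, and it is bounded in $C^{\vartheta_1}$.

Suppose $u$ is defined on $[0,\ft^n]$ and $u(\ft^n)$ has a deterministic bound in $C^{\vartheta_n}$. Apply case (C) with $T=1$ and $\vartheta_{n+1}<\beta<\beta'=\vartheta_n$ to the datum $u(\ft^n)$, the filtration $\{\mathcal F_{\ft^n+t}\}$ and the Brownian motions $B^k(\ft^n+\cdot)-B^k(\ft^n)$. This extends $u$, continuously in $C^{\vartheta_{n+1}}$ and with a deterministic bound, up to a stopping time $\ft^{n+1}$ with $\PP\{\ft^{n+1}<\ft^n+1\}\le2^{-n}$. By the Borel--Cantelli lemma $\ft^n\to\infty$, and we obtain a global $C^\vartheta$ solution.

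The last claim of Theorem \ref{thm:cauchy} follows since finitely many laws of $\|u(T)\|_2$ would form a tight family.
\end{proof}

\section{Convex integration scheme}

Fix an approximate solution of level $q$. We drop the index $q$ from $\tau,\ell,N,K$, and put
\[
\delta=\delta_{q+1},\qquad\lambda=\lceil\lambda_{q+1}\rceil,\qquad t_i=i\tau,\qquad\cE=\frac{\delta}{\lambda\ell}.
\]
We shall often use $\ell/\tau=N^{-3}\delta^{1/2}$, which implies $\delta^{1/2}/(\lambda\tau)\le\cE$.

\subsection{Exact solutions}
For $0\le t_i\le T$ let $v_i$ solve
\begin{align}\label{eq:exact}
\sD_qv_i+\cP(v_i\cdot\nabla v_i)\,dt=0,\qquad v_i(t_i)=\mathbf 1_{\{t_i\le\ft_q\}}u_q(t_i)*\psi_\ell.
\end{align}
In case (C) we instead take $v_0(0)=\uin*\psi_\ell$. By Lemma \ref{lem:local}, $v_i$ exists as a regular process on $[t_i,t_{i+2}]$ until $\|\nabla v_i\|_\infty$ reaches $1/\tau$. Put $Z_i=\cZ(v_i-u_q)$.

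\begin{lem}\label{lem:exact}
There is a stopping time $\fs\le\ft_q$ with $\PP\{\fs<\ft_q\}\le\frac12\lambda_q^{-1}$ such that every $v_i$ exists on $[t_i,t_{i+2}\wedge\fs]$, and on this interval
\begin{align}\label{eq:vi}
\|J_5v_i\|_p\le N^{-4}\tau^{-1},\qquad\|J_4v_i\|_\infty\lesssim N^{-3}\tau^{-1},\qquad\|Z_i\|_p\le N\ell^2\tau^{-1}.
\end{align}
\end{lem}
\begin{proof}
We first claim that, on $\{t_i\le\ft_q\}$,
\[
\|J_5v_i(t_i)\|_p\lesssim N^{-5}\tau^{-1},\qquad\|Z_i(t_i)\|_p\lesssim\ell^2\tau^{-1}.
\]
For the data in \eqref{eq:exact} this follows from \eqref{eq:lip} and $\|f*\psi_\ell-f\|_p\lesssim\ell^2\|\nabla^2f\|_p$, applied to $f=\cZ u_q$. For $v_0$ in case (C), we have $\|J_5v_0(0)\|_p\lesssim\ell^{\beta'-1}$. Since $\cZ\uin\in C^{1+\beta'}$, we also have $\|Z_0(0)\|_p\lesssim\ell_{q-1}^{1+\beta'}$ if $q\ge1$. So \eqref{eq:P3} applies. If $q=0$ we use instead $\|Z_0(0)\|_p\lesssim1\le\ell_0^2/\tau_0$, which holds because $A=a^3$.

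By Lemma \ref{lem:rules}(a) and \eqref{eq:I5}, $f=J_5v_i$ satisfies
\[
\sD_{X+\sM^5}f+v_i\cdot\nabla f\,dt=-\sM^5[v_i]f\,dt,\qquad\|\sM^5[v_i]f\|_p\lesssim\tau^{-1}\|f\|_p,
\]
where $X+\sM^5$ denotes the family $X_k+\sM^5[\sigma_k]$. Lemma \ref{lem:transport} applies with $\Lambda=N^{-5}\tau^{-1}$. Let $\fs'$ be the minimum of $\ft_q$ and of the first time at which $\|J_5v_i\|_p=N^{-4}\tau^{-1}$ for some $i$. Up to $\fs'$, the second bound in \eqref{eq:vi} holds by \eqref{eq:sobolev}. In particular $\|\nabla v_i\|_\infty<1/\tau$, so $v_i$ exists.

Next, subtract \eqref{eq:approx} from \eqref{eq:exact} and apply $\cZ$. By \eqref{eq:I2},
\begin{align*}
\sD_{X+\sM^2}Z_i+v_i\cdot\nabla Z_i\,dt=&-\Big(\sM^2[v_i]Z_i+\cZ\cP\big((v_i-u_q)\cdot\nabla u_q\big)+\cZ F_q\Big)dt\\
&-\sum_k\cZ H_{q,k}\,dB^k.
\end{align*}
By \eqref{eq:skew}, \eqref{eq:lip} and \eqref{eq:err}, Lemma \ref{lem:transport} applies up to $\fs'$ with $\Lambda=\ell^2\tau^{-1}$. Let $\fs$ be the minimum of $\fs'$ and of the first time at which $\|Z_i\|_p=N\ell^2\tau^{-1}$ for some $i$.

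All these norms start strictly below their thresholds and are continuous in time. So \eqref{eq:vi} holds up to and including $\fs$. Finally,
\[
\PP\{\fs<\ft_q\}\le2(T\lambda_q^5+1)e^{-c\varepsilon^2(\log\lambda_q)^2}\le\tfrac12\lambda_q^{-1}.\qedhere
\]
\end{proof}

\subsection{Gluing}
We work on $[0,\fs]$. For $i\ge1$ and $t\in[t_i,t_{i+1}]$ put $y_i=v_i-v_{i-1}$ and $Y_i=\cZ y_i=Z_i-Z_{i-1}$. By \eqref{eq:vi}, the bound $\ell^j\|\nabla^jY_i\|_p\lesssim N\ell^2/\tau$ holds for $j=0$ and for $2\le j\le6$, and hence also for $j=1$. By \eqref{eq:vi} and \eqref{eq:lip}, the same bound holds for $Z_i$ with $j\le2$. Therefore \eqref{eq:sobolev} gives
\begin{align}\label{eq:Y}
\ell^j\|\nabla^jY_i\|_\infty\lesssim N^2\ell^2/\tau\quad(j\le3),\qquad\|v_i-u_q\|_\infty\lesssim N^2\ell/\tau=N^{-1}\delta^{1/2}.
\end{align}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1/4,\infty)$, and let $\chi_i(t)=\chi(t/\tau-i)$. On $[0,t_1]$ put $\bar u=v_0$ and $\bar R=0$. On $[t_i,t_{i+1}]$, $i\ge1$, put
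\[
\bar u=\chi_iv_i+(1-\chi_i)v_{i-1},\qquad\bar R=\chi_i'(Y_i+Y_i^T)-\chi_i(1-\chi_i)\big(y_i\otimes y_i-\tfrac13|y_i|^2\Id\big).
\]
The tensor $\bar R$ is symmetric and trace-free, and it vanishes outside the intervals $[t_i,t_i+\tau/4]$, $i\ge1$. Since the noise in \eqref{eq:exact} is linear,
\begin{align}\label{eq:glued}
\sD_q\bar u+\cP(\bar u\cdot\nabla\bar u)\,dt=\cP\dvg\bar R\,dt.
\end{align}
There is no martingale error any more. By \eqref{eq:vi} and \eqref{eq:Y},
\begin{align}\label{eq:ubar}
\|J_4\bar u\|_\infty\lesssim N^{-3}\tau^{-1},\qquad\|\bar u-u_q\|_\infty\lesssim N^{-1}\delta^{1/2},\qquad\|\bar R\|_\infty\lesssim N^{-2}\delta.
\end{align}
An integration by parts gives $|\langle u_q,\bar u-u_q\rangle|\le\|\nabla u_q\|_\infty\max_i\|Z_i\|_p\le N^{-2}\delta$. Using this, and then \eqref{eq:glued} with the skew-symmetry of $L_k$, we find
\begin{align}\label{eq:enbar}
\big|\|\bar u\|_2^2-\|u_q\|_2^2\big|\lesssim N^{-2}\delta,\qquad\Big|\frac d{dt}\|\bar u\|_2^2\Big|=2|\langle\bar R,\nabla\bar u\rangle|\lesssim\frac\delta\tau.
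\end{align}

\subsection{The phases}
For $i\ge0$ let $s_i=\max\{t_{i-1},0\}$. On $[s_i,t_{i+1}\wedge\fs]$, let $\Phi_i$ be the inverse of the stochastic flow of $\bar u\,dt+\sum_{k\in K}\sigma_k\circ dB^k$ started at $s_i$. The coefficients are smooth and divergence-free. Hence $\Phi_i$ is a smooth volume-preserving diffeomorphism, $\phi_i=\Phi_i-x$ is a regular periodic process, and
\begin{align}\label{eq:Phi}
\sD_X\Phi_i+\bar u\cdot\nabla\Phi_i\,dt=0,\qquad\Phi_i(x,s_i)=x;
\end{align}
see \cite[Chapters 4 and 6]{Ku}.

\begin{lem}\label{lem:phase}
There is a stopping time $\ft_{q+1}\le\fs$ with $\PP\{\ft_{q+1}<\fs\}\le\frac12\lambda_q^{-1}$ such that $\|J_3\phi_i\|_\infty\lesssim N^{-1}$ on $[s_i,t_{i+1}\wedge\ft_{q+1}]$ for all $i$.
\end{lem}
\begin{proof}
By \eqref{eq:D}, $\sD_Xx=\frac12\sum_kX_k\sigma_k\,dt+\sum_k\sigma_k\,dB^k$. So by \eqref{eq:Phi} and \eqref{eq:I4}, $f=J_m\phi_i$ satisfies
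\begin{align}\label{eq:jetphi}
\sD_{X+\sM^4}f+\bar u\cdot\nabla f\,dt=-\Big(\sM^4[\bar u]f+J_m\bar u+\tfrac12\sum_kJ_mX_k\sigma_k\Big)dt-\sum_kJ_m\sigma_k\,dB^k.
\end{align}
For $k\in K$ we have $\|J_m\sigma_k\|_\infty\lesssim\mu_k$ and $\|J_mX_k\sigma_k\|_\infty\lesssim\mu_k^2$. Take $m=4$. By \eqref{eq:sums} and \eqref{eq:ubar}, Lemma \ref{lem:transport} applies with $\Lambda=N^{-3}$. Let $\ft_{q+1}$ be the minimum of $\fs$ and of the first time at which $\|J_4\phi_i\|_p=N^{-2}$ for some $i$. The probability is bounded as in Lemma \ref{lem:exact}, and \eqref{eq:sobolev} gives the claim.
\end{proof}

From now on $t\le\ft_{q+1}$, and $G_i\coloneqq(\nabla\Phi_i)^{-1}$.

\subsection{Cutoffs and energy pumping}
Let $\eta\in C_c^\infty((-3/8,5/8))$ take values in $[0,1]$ and equal $1$ on $[-1/4,1/2]$. Put
\[
\eta_i(x,t)=\eta\big(t/\tau-i-\tfrac14\sin x_1\big).
\]
These functions have disjoint supports. Each $\eta_i$ vanishes for $t\notin(t_{i-1},t_{i+1})$ and equals $1$ for $t\in[t_i,t_i+\tau/4]$. In case (C) we use the indices $i\ge1$, and in case (E) the indices $i\ge0$. In both cases $\sum_i\eta_i^2\bar R=\bar R$.

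As $x_1$ varies, the argument of $\eta$ covers an interval of length $1/2$. Hence
\begin{align}\label{eq:eta}
1\lesssim\sum_i\int\eta_i^2\,dx\le1
\end{align}
for $t\ge0$ in case (E), and for $t\ge\tau$ in case (C). Define
\[
\rho(t)=\delta\quad\text{in case (C)},\qquad\rho(t)=\frac{e(t)(1-\delta_{q+2})-\|\bar u(t)\|_2^2}{3\sum_i\int\eta_i^2\,dx}\quad\text{in case (E)}.
\]
By \eqref{eq:en} and \eqref{eq:enbar}, the numerator lies between $e\delta/2$ and $3e\delta/2$. Using also $\tau\le\delta$, we get in both cases
\begin{align}\label{eq:rho}
\delta\lesssim\rho\lesssim\delta,\qquad|\rho'|\lesssim\delta/\tau.
\end{align}

\subsection{The perturbation}
We recall the Mikado flows of \cite[Section 2]{DS}. There are a finite set of directions $\xi\in\Z^3\setminus\{0\}$, smooth functions $\Gamma_\xi$ on a neighbourhood of $\Id$ in the symmetric matrices, and functions $W_\xi\in C^\infty(\T^3)$ with disjoint supports, such that
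\[
R=\sum_\xi\Gamma_\xi(R)^2\,\xi\otimes\xi,\qquad\xi\cdot\nabla W_\xi=0,\qquad\int W_\xi=0,\qquad\int W_\xi^2=1.
\]
The fields $W_\xi\,\xi$ and $(W_\xi^2-1)\xi$ are solenoidal. We write them as $\dvg U_\xi$ and $\dvg V_\xi$, with $U_\xi,V_\xi$ smooth and skew-symmetric.

For any skew-symmetric field $U$,
\begin{align}\label{eq:piola}
\dvg\big(G_iU(\lambda\Phi_i)G_i^T\big)=\lambda\,G_i(\dvg U)(\lambda\Phi_i).
\end{align}
Indeed, the columns of $G_i$ are divergence-free because $\det\nabla\Phi_i=1$. They are also the coordinate vector fields of the chart $\Phi_i$, so they commute, and the term in which $G_i$ is differentiated vanishes by skew-symmetry.

By \eqref{eq:ubar}, \eqref{eq:rho} and Lemma \ref{lem:phase}, the matrix $R_i=\nabla\Phi_i(\Id-\bar R/\rho)\nabla\Phi_i^T$ is within $CN^{-1}$ of $\Id$. We may thus define
\[
a_{i,\xi}=\eta_i\rho^{1/2}\Gamma_\xi(R_i),\qquad\zeta=\frac1\lambda\sum_{i,\xi}a_{i,\xi}\,G_iU_\xi(\lambda\Phi_i)G_i^T,\qquad w=\dvg\zeta,\qquad u_{q+1}=\bar u+w.
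\]
Since $\zeta$ is skew-symmetric, $w$ is solenoidal. By \eqref{eq:piola}, $w=w_o+w_c$ with
\[
w_o=\sum_{i,\xi}a_{i,\xi}W_\xi(\lambda\Phi_i)\,G_i\xi,\qquad w_c=\frac1\lambda\sum_{i,\xi}G_iU_\xi(\lambda\Phi_i)G_i^T\,\nabla a_{i,\xi}.
\]
The summands of $w_o$ have disjoint supports. Using \eqref{eq:piola} once more,
\begin{align}\label{eq:wowo}
w_o\otimes w_o+\bar R=\rho\sum_i\eta_i^2\,\Id+\sum_{i,\xi}f_{i,\xi}\otimes\dvg\Xi_{i,\xi},
\end{align}
where $f_{i,\xi}=a_{i,\xi}^2G_i\xi$ and $\Xi_{i,\xi}=\lambda^{-1}G_iV_\xi(\lambda\Phi_i)G_i^T$.

\subsection{The new errors}
By \eqref{eq:glued},
\begin{align}\label{eq:decomp}
\sD_qu_{q+1}+\cP(u_{q+1}\cdot\nabla u_{q+1})\,dt={}&\underbrace{\sD_qw+\cP(\bar u\cdot\nabla w)\,dt}_{\eqqcolon\,F^{trans}dt+\sum_{k\in K}H_{q+1,k}dB^k}+\underbrace{\cP(w\cdot\nabla\bar u)}_{\eqqcolon\,F^{Nash}}dt\\
&+\underbrace{\cP\dvg(w_o\otimes w_o+\bar R)}_{\eqqcolon\,F^{osc}}dt+\underbrace{\cP\dvg(w\otimes w-w_o\otimes w_o)}_{\eqqcolon\,F^{corr}}dt.\nonumber
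\end{align}
It remains to pass from $\sD_q$ to $\sD_{q+1}$. The process $u_{q+1}$ has no $dB^k$ component for $k\in K^{new}\coloneqq K_{q+1}\setminus K_q$. So by \eqref{eq:D}, equation \eqref{eq:approx} holds at level $q+1$ with
\begin{gather*}
H_{q+1,k}=L_ku_{q+1}\quad(k\in K^{new}),\qquad F^{new}\coloneqq\tfrac12\sum_{k\in K^{new}}L_k^2u_{q+1},\\
F_{q+1}=F^{trans}+F^{Nash}+F^{osc}+F^{corr}+F^{new}.
\end{gather*}

\section{Iterative estimates}

For a regular process $f$, define $\dot f$ and $f^{(k)}$ by
\[
\sD_Xf+\bar u\cdot\nabla f\,dt=\dot f\,dt+\sum_{k\in K}f^{(k)}dB^k.
\]
We say that $f$ is \emph{slow of size $\Lambda$} if, for $j\le2$ and every $r\in(1,\infty)$,
\[
\ell^j\|\nabla^jf\|_\infty\lesssim\Lambda,\qquad\|\dot f\|_r\lesssim\Lambda/\tau,\qquad\|f^{(k)}\|_r\lesssim\Lambda\mu_k,
\]
with constants that may depend on $r$. By Lemma \ref{lem:rules}(c) and $\sum_{k\in K}\mu_k^2\lesssim1/\tau$, a smooth function of slow processes of size $1$ is slow of size $1$, provided they range in a fixed compact subset of its domain. In particular, sizes multiply under products.

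\begin{prop}\label{prop:slow}
On $[s_i,t_{i+1}\wedge\ft_{q+1}]$, the process $G_i$ is slow of size $1$ and $a_{i,\xi}$ is slow of size $\delta^{1/2}$.
\end{prop}
\begin{proof}
It suffices to show that $\rho/\delta$, $\eta_i$, $\nabla\Phi_i$ and $\bar R/\delta$ are slow of size $1$. For $\rho/\delta$ this is \eqref{eq:rho}. For $\eta_i$ we have
\[
\dot\eta_i=\partial_t\eta_i+\bar u\cdot\nabla\eta_i+\tfrac12\sum_kX_k^2\eta_i,\qquad\eta_i^{(k)}=X_k\eta_i,
\]
and we use $\|\bar u\|_\infty\lesssim1/\tau$, $|X_k\eta_i|\lesssim\mu_k$ and $|X_k^2\eta_i|\lesssim\mu_k^2$. For $\nabla\Phi_i$ we use Lemma \ref{lem:phase}, equation \eqref{eq:jetphi} with $m=1$, Lemma \ref{lem:rules}(b) and \eqref{eq:tame}.

For $\bar R$, we start from
\[
\sD_qy_i+\cP(v_i\cdot\nabla y_i+y_i\cdot\nabla v_{i-1})\,dt=0.
\]
Rewrite this equation by \eqref{eq:I1}, and its image under $\cZ$ by \eqref{eq:I2}. Then pass to $\sD_X$ by Lemma \ref{lem:rules}(b). Using $|\bar u-v_i|\le|y_i|$, \eqref{eq:tame} and \eqref{eq:skew}, we obtain
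\begin{align*}
\|\dot y_i\|_r&\lesssim\|y_i\|_\infty\|\nabla y_i\|_\infty+\tau^{-1}\|y_i\|_\infty,&\|y_i^{(k)}\|_r&\lesssim\mu_k\|y_i\|_\infty,\\
\|\dot Y_i\|_r&\lesssim\|y_i\|_\infty\|\nabla Y_i\|_\infty+\tau^{-1}\|Y_i\|_\infty,&\|Y_i^{(k)}\|_r&\lesssim\mu_k\|Y_i\|_\infty.
\end{align*}
By \eqref{eq:Y} and $\|\nabla y_i\|_\infty\lesssim1/\tau$, it follows that $y_i$ is slow of size $N^2\ell/\tau$ and $Y_i$ is slow of size $N^4\ell^2/\tau$. Since $\chi_i$ and $\tau\chi_i'$ are slow of size $1$, the stress $\bar R$ is slow of size $N^4\ell^2/\tau^2=N^{-2}\delta$.
\end{proof}

\subsection{Estimate on the velocity}
At each time at most two indices $i$ contribute to $\zeta$. From Proposition \ref{prop:slow}, Lemma \ref{lem:phase} and $\lambda\ell\ge1$ we get
\begin{align}\label{eq:w}
\|\nabla^j\zeta\|_\infty\lesssim\delta^{1/2}\lambda^{j-1}\quad(j\le2),\qquad\|w_o\|_\infty\lesssim\delta^{1/2},\qquad\|w_c\|_\infty\lesssim\frac{\delta^{1/2}}{\lambda\ell}.
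\end{align}
Together with \eqref{eq:ubar}, \eqref{eq:lip} and $\tau^{-1}\le\lambda\delta^{1/2}$, this gives \eqref{eq:incr} and
\begin{align}\label{eq:newlip}
\|\nabla u_{q+1}\|_\infty\lesssim\delta_{q+1}^{1/2}\lambda_{q+1}=N_{q+1}^{-6}\tau_{q+1}^{-1}.
\end{align}

\subsection{Estimate on the transport error}
By \eqref{eq:Phi} and Lemma \ref{lem:rules}(c), $f=U_\xi(\lambda\Phi_i)$ satisfies $\dot f=0$ and $f^{(k)}=0$. So only the slow factors in $\zeta$ are differentiated, and
\[
\|\dot\zeta\|_p\lesssim\frac{\delta^{1/2}}{\lambda\tau},\qquad\|\zeta^{(k)}\|_p\lesssim\mu_k\frac{\delta^{1/2}}\lambda.
\]
Let $\sM_k=\sM^3[\sigma_k]$. Since $w=\cP\dvg\zeta$, identity \eqref{eq:I3} and Lemma \ref{lem:rules}(a),(b) give
\begin{align*}
F^{trans}&=\cP\dvg\Big(\dot\zeta+\sM^3[\bar u]\zeta+\sum_{k\in K}\sM_k\zeta^{(k)}+\tfrac12\sum_{k\in K}\big([X_k,\sM_k]+\sM_k^2\big)\zeta\Big),\\
H_{q+1,k}&=\cP\dvg\big(\zeta^{(k)}+\sM_k\zeta\big),\qquad k\in K.
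\end{align*}
The operator $\cG=\cZ\cP\dvg$ is bounded on $L^p$. By \eqref{eq:tame} and \eqref{eq:sums},
\begin{align}\label{eq:trans}
\|F^{trans}\|_{-1}\lesssim\cE,\qquad\sum_{k\in K}\|H_{q+1,k}\|_{-1}^2\lesssim\cE^2\tau^2\sum_{k\in K}\mu_k^2\lesssim\tau_{q+1}\cE^2.
\end{align}

\subsection{Estimate on the Nash, oscillation and corrector errors}
By \eqref{eq:skew} and \eqref{eq:w}, we have $\|F^{Nash}\|_{-1}\lesssim\|\zeta\|_\infty/\tau$ and $\|F^{corr}\|_{-1}\lesssim\delta^{1/2}\|w_c\|_\infty$. The first term on the right of \eqref{eq:wowo} is annihilated by $\cP\dvg$, so
\[
F^{osc}=\sum_{i,\xi}\cP\big((\dvg\Xi_{i,\xi})\cdot\nabla f_{i,\xi}\big).
\]
Here $\Xi_{i,\xi}$ is skew-symmetric, $\|\Xi_{i,\xi}\|_\infty\lesssim1/\lambda$ and $\|\nabla f_{i,\xi}\|_\infty\lesssim\delta/\ell$. Using \eqref{eq:skew} again, we conclude that
\begin{align}\label{eq:osc}
\|F^{Nash}\|_{-1}+\|F^{osc}\|_{-1}+\|F^{corr}\|_{-1}\lesssim\cE.
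\end{align}

\subsection{Estimate on the new modes}
Let $k\in K^{new}$, so that $n_k>1/\ell$ and $\|\cZ\sigma_k\|_\infty\lesssim c_k\ell$. By \eqref{eq:skew} and \eqref{eq:newlip},
\[
\|L_ku_{q+1}\|_{-1}\lesssim c_k\ell\,\tau_{q+1}^{-1}.
\]
Since $L_k^2u_{q+1}=\cP\dvg(L_ku_{q+1}\otimes\sigma_k)$, we also have
\[
\|L_k^2u_{q+1}\|_{-1}\lesssim c_k\|L_ku_{q+1}\|_p\lesssim c_k^2\,\tau_{q+1}^{-1}.
\]
Now \eqref{eq:P2} implies $\tau_{q+1}\ell^{2+2\gamma}\le N^{-6}\ell_{q+1}^4$, and hence also $\tau_{q+1}\ell^{2\gamma}\le N^{-6}\ell_{q+1}^2$. Summing over $k$ with \eqref{eq:sums},
\begin{align}\label{eq:new}
\sum_{k\in K^{new}}\|H_{q+1,k}\|_{-1}^2\lesssim N^{-6}\ell_{q+1}^4\tau_{q+1}^{-3},\qquad\|F^{new}\|_{-1}\lesssim N^{-6}\ell_{q+1}^2\tau_{q+1}^{-2}.
\end{align}

\subsection{Estimate on the energy}
Integrate the trace of \eqref{eq:wowo}, and integrate by parts in the last sum. Since $\bar R$ is trace-free, this and \eqref{eq:w} give
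\begin{align}\label{eq:enw}
\Big|\|w\|_2^2-3\rho\sum_i\int\eta_i^2\,dx\Big|\lesssim\cE,\qquad|\langle\bar u,w\rangle|=|\langle\nabla\bar u,\zeta\rangle|\lesssim\cE.
\end{align}

\section{Proof of Proposition \ref{prop:it}}\label{sec:proof}

The process $u_{q+1}$ is regular on $[0,\ft_{q+1}]$. In particular it is adapted, because $v_i$ and $\Phi_i$ solve equations forward in time and $\rho(t)$ depends only on $\bar u(t)$ and $e(t)$. Lemmas \ref{lem:exact} and \ref{lem:phase} give $\PP\{\ft_{q+1}<\ft_q\}\le\lambda_q^{-1}$. We have already proved \eqref{eq:incr}, and \eqref{eq:newlip} implies \eqref{eq:lip} at level $q+1$ for large $a$.

By \eqref{eq:P1}, $\cE\le N^{-1}\ell_{q+1}^2\tau_{q+1}^{-2}\le N^{-1}\delta_{q+2}$. So \eqref{eq:trans}, \eqref{eq:osc} and \eqref{eq:new} yield
\[
\|F_{q+1}\|_{-1}\lesssim N^{-1}\ell_{q+1}^2\tau_{q+1}^{-2},\qquad\sum_{k\in K_{q+1}}\|H_{q+1,k}\|_{-1}^2\lesssim N^{-2}\ell_{q+1}^4\tau_{q+1}^{-3}.
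\]
This is \eqref{eq:err} at level $q+1$, once $a$ is large.

In case (C), $w(0)=0$, so $u_{q+1}(0)=\uin*\psi_{\ell_q}$. For $t\ge\tau$, \eqref{eq:eta} and \eqref{eq:enw} give $\|w\|_2^2\gtrsim\delta$. Together with \eqref{eq:ubar}, this gives the lower bound on $\|u_{q+1}-u_q\|_2$.

In case (E), \eqref{eq:enw} and the definition of $\rho$ give
\[
\big|e(1-\delta_{q+2})-\|u_{q+1}\|_2^2\big|\lesssim N^{-1}\delta_{q+2},
\]
which implies \eqref{eq:en} at level $q+1$. At time $0$ only the index $i=0$ contributes to $w$, and $\bar u=u_q*\psi_\ell$, $\bar R=0$, $\Phi_0=x$. So $u_{q+1}(0)$ is determined by $u_q(0)$ and $e(0)$. \qed

\section{Proof of Theorem \ref{thm:rigid}}

In this section the noise is \eqref{eq:kraichnan}, and implicit constants depend on $\alpha$, $\nu$ and the exponents involved.

\subsection{Weighted energy balance}
Let $P_\xi$ be the orthogonal projection onto $\xi^\perp$. For distinct $\xi,\eta\in\Z^3\setminus\{0\}$ put
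\[
\mathsf k(\xi,\eta)=\nu^2\frac{|P_{\eta-\xi}\xi|^2}{|\eta-\xi|^{3+2\alpha}},\qquad|P_{\eta-\xi}\xi|=\frac{|\xi\wedge\eta|}{|\eta-\xi|}\le\min\{|\xi|,|\eta|\}.
\]
For a real, even, bounded weight $m$, let $\sm$ be the corresponding Fourier multiplier, and define
\[
S_m(\xi)=\sum_\eta\mathsf k(\xi,\eta)\big(m(\eta)-m(\xi)\big)P_\eta.
\]
Suppose that $w$ satisfies \eqref{eq:weak} with $u\otimes u$ replaced by a matrix field $Q$, and that $w$ and $Q$ are locally bounded in $L^2$. If $|m(\xi)|\lesssim|\xi|^{-2}$, then
\begin{align}\label{eq:balance}
d\langle\sm w,w\rangle=\Big(2\langle Q,\nabla\sm w\rangle+\sum_\xi S_m(\xi)\hat w(\xi)\cdot\overline{\hat w(\xi)}\Big)dt+2\sum_k\langle w,L_k\sm w\rangle\,dB^k.
\end{align}
Indeed, for finitely supported $m$ this is It\^o's formula together with the identities
\begin{align*}
\sum_k\langle\sm L_kw,L_kw\rangle&=\sum_{\xi,\eta}\mathsf k(\xi,\eta)m(\eta)|P_\eta\hat w(\xi)|^2,\\
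2\langle w,\mathcal A\sm w\rangle&=-\sum_{\xi,\eta}\mathsf k(\xi,\eta)m(\xi)|P_\eta\hat w(\xi)|^2.
\end{align*}
These are obtained by replacing each cosine--sine pair in \eqref{eq:kraichnan} by $\nu|h|^{-3/2-\alpha}a_{h,j}e^{\pm ih\cdot x}$, which is a unitary change of basis. The general case follows by dominated convergence, since $\sum_\eta\mathsf k(\xi,\eta)(|\xi|^{-2}+|\eta|^{-2})\lesssim1$.

\begin{lem}\label{lem:symbol}
Let $0\le s<1$. If $|\nabla^jm(\xi)|\lesssim|\xi|^{-2s-j}$ on $\R^3\setminus\{0\}$ for $j\le2$, then $|S_m(\xi)|\lesssim|\xi|^{2-2\alpha-2s}$. If $m(\xi)=|\xi|^{-2s}$ with $s>0$, then there are $c,C>0$ such that
\[
S_m(\xi)z\cdot\bar z\le\big(C-c|\xi|^{2-2\alpha}\big)|\xi|^{-2s}|z|^2\qquad\forall z\perp\xi.
\]
\end{lem}
\begin{proof}
Symmetrizing in $h=\eta-\xi$, we have $S_m(\xi)=\nu^2\sum_{h\ne0}g_\xi(h)$ with
\[
g_\xi(h)=\frac{|P_h\xi|^2}{2|h|^{3+2\alpha}}\sum_\pm\big(m(\xi\pm h)-m(\xi)\big)P_{\xi\pm h},
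\]
and $g_\xi(\pm\xi)=0$. We use Taylor's formula for $|h|\le|\xi|/2$, and $|P_h\xi|\le\min\{|\xi|,|\xi\pm h|\}$ otherwise. This gives
\begin{align}\label{eq:dom}
|g_\xi(h)|\lesssim|\xi|^{2-2s}|h|^{-3-2\alpha}\min\{1,|h|^2/|\xi|^2\},
\end{align}
and the first claim follows by summation.

Let $m=|\cdot|^{-2s}$ and $n=\xi/|\xi|$. By homogeneity, $\nu^{-2}|\xi|^{2s+2\alpha-2}S_m(\xi)$ is a Riemann sum of $\int g_n(h)\,dh$ with mesh $1/|\xi|$. The function $g_n(h)$ is jointly continuous for $h\ne0$ and obeys \eqref{eq:dom}. So the difference between the sum and the integral tends to $0$ as $|\xi|\to\infty$, uniformly in $n$.

For a real unit vector $z\perp n$, the quantity $\mathcal I=\int g_n(h)z\cdot z\,dh$ does not depend on $n$ and $z$, by rotation invariance. It remains to show that $\mathcal I<0$. We have
\[
\mathcal I=\lim_{r\to0}\int_{|\eta-n|>r}k(\eta)\big(|\eta|^{-2s}-1\big)d\eta,\qquad k(\eta)=\frac{|n\wedge\eta|^2|P_\eta z|^2}{|\eta-n|^{5+2\alpha}}.
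\]
The inversion $\eta\mapsto\eta/|\eta|^2$ transforms $k(\eta)\,d\eta$ into $|\eta|^{2\alpha-5}k(\eta)\,d\eta$. It changes the domain of integration by a set of measure $O(r^4)$ on which the integrand is $O(r^{-2-2\alpha})$, and this is negligible. Averaging the two expressions,
\[
\mathcal I=\frac12\int_{\R^3}k(\eta)\big(|\eta|^{-2s}-1\big)\big(1-|\eta|^{2s+2\alpha-5}\big)d\eta.
\]
Since $s>0$ and $2s+2\alpha<5$, the last two factors have opposite signs. Hence $\mathcal I<0$.
\end{proof}

\subsection{Estimate on the nonlinear term}

\begin{lem}\label{lem:nonlin}
Let $0<\vartheta<1$, let $u\in C^\vartheta$ and $w\in L^2$ be solenoidal, and put $\varphi=|\nabla|^{-1}w$. Then
\[
|\langle w\otimes u,\nabla\varphi\rangle|+|\langle u\otimes w,\nabla\varphi\rangle|\lesssim\|u\|_{C^\vartheta}\|w\|_{H^{-\vartheta/2}}^2.
\]
\end{lem}
\begin{proof}
Let $\|u\|_{C^\vartheta}=1$. Let $w_j,\varphi_j$ be the parts of $w,\varphi$ with frequencies in $[2^j,2^{j+1})$. Consider a pair $(w_j,\varphi_l)$, and put $n=\max\{j,l\}-1$. Let $v$ be a smooth Fourier truncation of $u$ to $|\xi|<2^n$, so that $\|u-v\|_\infty\lesssim2^{-n\vartheta}$ and $\|\nabla v\|_\infty\lesssim2^{n(1-\vartheta)}$. The contribution of $u-v$ to both forms is bounded by a constant times
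\begin{align}\label{eq:pair}
2^{-n\vartheta}\|w_j\|_2\|w_l\|_2.
\end{align}

The field $v$ contributes only if $|j-l|\le1$. Then $\langle v\otimes w_j,\nabla\varphi_l\rangle=-\langle w_j\cdot\nabla v,\varphi_l\rangle$ also obeys \eqref{eq:pair}. In the other form we add the pairs $(j,l)$ and $(l,j)$:
\[
\langle w_j,v\cdot\nabla\varphi_l\rangle+\langle w_l,v\cdot\nabla\varphi_j\rangle=\langle w_j,[v\cdot\nabla,S]w_l\rangle.
\]
Here $S$ is a smooth even multiplier, supported at frequencies of order $2^n$, which equals $|\nabla|^{-1}$ on both shells. Its kernel has first absolute moment $O(2^{-2n})$. So the last expression is at most $C2^{-2n}\|\nabla v\|_\infty\|w_j\|_2\|\nabla w_l\|_2$, and it obeys \eqref{eq:pair} too.

Finally, $2^{-n\vartheta}\lesssim2^{-\vartheta|j-l|/2}\,2^{-\vartheta j/2}\,2^{-\vartheta l/2}$, and we sum over $j,l$ by Young's inequality.
\end{proof}

\subsection{Uniqueness}
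Let $u_1,u_2$ be $C^\vartheta$ solutions with the same datum. Put $w=u_1-u_2$ and $Q=w\otimes u_1+u_2\otimes w$. Let $\fs$ be the first time at which $\|u_1\|_{C^\vartheta}+\|u_2\|_{C^\vartheta}\ge R$, and let $s=\max\{1/2,1-\alpha\}$.

Apply \eqref{eq:balance} up to $t\wedge\fs$ with $m(\xi)=|\xi|^{-2s}(1+\epsilon^2|\xi|^2)^{-1}$, and take expectations. Since $s\ge1/2$ and $2-2\alpha-2s\le0$, the operators $\nabla\sm$ and the symbols $S_m$ are bounded uniformly in $\epsilon$, by Lemma \ref{lem:symbol}. So we may let $\epsilon\to0$. The second part of that lemma then gives
\[
\mathbb E\|w(t\wedge\fs)\|_{H^{-s}}^2\le\mathbb E\int_0^{t\wedge\fs}\Big(2\langle Q,\nabla|\nabla|^{-2s}w\rangle-c\|w\|_{H^{1-\alpha-s}}^2+C\|w\|_{H^{-s}}^2\Big)dr.
\]
If $\alpha<1/2$, then $1-\alpha-s=0$. The nonlinear term is at most $CR\|w\|_2\|w\|_{H^{1-2s}}$, and $1-2s<0$. If $\alpha\ge1/2$, then $s=1/2$ and $\vartheta>0$. By Lemma \ref{lem:nonlin} the nonlinear term is at most $CR\|w\|_{H^{-\vartheta/2}}^2$, and $-\vartheta/2<1/2-\alpha$ by assumption.

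In both cases, interpolation bounds the nonlinear term by $c\|w\|_{H^{1-\alpha-s}}^2+C_R\|w\|_{H^{-s}}^2$. Gronwall's lemma gives $w=0$ up to $\fs$. Letting $R\to\infty$ proves part $i$).

\subsection{Conservation of energy}
Apply \eqref{eq:balance} to $w=u$ and $Q=u\otimes u$, with $\sm f=f*\psi_\epsilon*\psi_\epsilon$, after stopping when $\|u\|_{C^\vartheta}$ reaches $R$. Write $f_\epsilon=f*\psi_\epsilon$. For divergence-free $v$ we have, as in \cite{CET},
\[
\langle u\otimes v,\nabla\sm u\rangle=\big\langle(u\otimes v)_\epsilon-u_\epsilon\otimes v_\epsilon,\nabla u_\epsilon\big\rangle=O\Big(\epsilon^{2\vartheta-1}\sup_{|h|\lesssim\epsilon}\|v(\cdot+h)-v\|_\infty\Big).
\]
With $v=u$, the nonlinear term is $O(\epsilon^{3\vartheta-1})$. With $v=\sigma_k$, the martingale has quadratic variation rate bounded by
\[
C\epsilon^{4\vartheta-2}\sum_kc_k^2\min\{1,\epsilon^2n_k^2\}\lesssim\epsilon^{4\vartheta+2\alpha-2}.
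\]
Both tend to $0$. Finally, $S_m(\xi)\to0$ for each $\xi$, and $|S_m(\xi)|\lesssim|\xi|^{2-2\alpha}$ by Lemma \ref{lem:symbol} with $s=0$. Since $C^\vartheta\subset H^{1-\alpha}$, the remaining term vanishes by dominated convergence. This proves part $ii$). \qed

\appendix

\section{Local smooth solutions}

The next lemma is a variant of the local well-posedness theorem of \cite{Go}. We include a proof for completeness.

\begin{lem}\label{lem:local}
Let $K$ be finite and $R>0$. Let $v^0$ be solenoidal and $\mathcal F_s$-measurable, with a deterministic bound in every $H^m$. Then
\[
dv+\cP(v\cdot\nabla v)\,dt+\sum_{k\in K}L_kv\circ dB^k=0,\qquad v(s)=v^0,
\]
has a regular solution on any bounded time interval, up to the first time at which $\|\nabla v\|_\infty\ge R$.
\end{lem}
\begin{proof}
Constants may now depend on $K$, $R$ and $\ell$. Let $\|v\|_{(m)}=\|J_mv\|_2$, which is equivalent to the $H^m$ norm on solenoidal fields. By \eqref{eq:I5}, $J_mL_k=(X_k+\sM_k)J_m$, where $X_k$ is skew-adjoint and $\sM_k$, $[X_k,\sM_k]$ are bounded on $L^2$. For $\sA=X_k+\sM_k$ and $S=\sM_k+\sM_k^*$ we have
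\[
\langle\sA^2f,f\rangle+\|\sA f\|_2^2=\tfrac12\langle[S,X_k]f,f\rangle+\langle\sM_kf,Sf\rangle.
\]
Hence, using \eqref{eq:I5} also for the nonlinear term,
\begin{align}\label{eq:closed}
\begin{gathered}
|\langle L_kv,v\rangle_{(m)}|+\big|\langle L_k^2v,v\rangle_{(m)}+\|L_kv\|_{(m)}^2\big|\lesssim\|v\|_{(m)}^2,\\
|\langle\cP(v\cdot\nabla v),v\rangle_{(m)}|\lesssim\|\nabla v\|_\infty\|v\|_{(m)}^2.
\end{gathered}
\end{align}

Let $\theta$ be a Lipschitz cutoff equal to $1$ on $[0,R]$ and to $0$ on $[2R,\infty)$. Let $\Pi_n$ be the projection on the frequencies $|\xi|\le n$, and solve the finite-dimensional equation
\[
dv^n=\Pi_n\Big(-\theta(\|\nabla v^n\|_\infty)\cP(v^n\cdot\nabla v^n)+\tfrac12\sum_kL_k^2v^n\Big)dt-\sum_k\Pi_nL_kv^n\,dB^k,\qquad v^n(s)=\Pi_nv^0.
\]
The projection $\Pi_n$ is orthogonal for every $\|\cdot\|_{(m)}$. So \eqref{eq:closed} bounds all moments of $\sup_t\|v^n\|_{(m)}$, uniformly in $n$, for every $m$.

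Let $n<n'$, and stop when $\|v^n\|_{(8)}+\|v^{n'}\|_{(8)}$ reaches a level $R'$. Removing the projections from the two equations produces errors of size $C_{R'}/n$ in $H^4$. Using \eqref{eq:closed} for $v^n-v^{n'}$ and the embedding $H^3\subset W^{1,\infty}$, we see that $\Theta=\|v^n-v^{n'}\|_{(3)}^2+n^{-2}$ has drift at most $C_{R'}\Theta$ and quadratic variation rate at most $C_{R'}\Theta^2$. Thus $v^n$ is Cauchy in probability in $C_tH^3$, and by interpolation in every $C_tH^m$. The limit is regular, and it solves the equation as long as the cutoff equals $1$.
\end{proof}

\end{document}
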